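# Random-data Cauchy Problem for the Two-dimensional Periodic Navier–Stokes Equations with Almost White Initial Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Navier–Stokes equations on $\mathbb T^2$ with a homogeneous Gaussian initial velocity whose Fourier coefficients have size $O((\log\log|k|)^{-25})$. Up to this doubly logarithmic factor the datum may be as rough as white noise. It then belongs, almost surely, neither to $H^{-1}$ nor to the largest critical space $B^{-1}_{\infty,\infty}$. We prove that, almost surely, the solutions with truncated data converge to a global solution which is smooth for $t>0$ and independent of the truncation. No renormalization and no smallness assumption are needed.

## 1. Introduction

This paper is concerned with the Navier–Stokes equations on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$:
$$
\left\{\begin{aligned}
&\partial_tu-\Delta u+(u\cdot\nabla)u+\nabla P=0,\qquad \nabla\cdot u=0&&\text{in }\mathbb R_+\times\mathbb T^2,\\
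&u(0)=u_0 .
\end{aligned}\right.\tag{1.1}
$$
The velocity $u$ and the pressure $P$ are periodic, and $u_0$ is a divergence-free distribution of mean zero.

For $u_0\in L^2$ the problem is classical and globally well-posed. The perturbative theory of Fujita and Kato [15] was carried as far as $BMO^{-1}$ by Koch and Tataru [20]. In dimension two, Gallagher and Planchon [17] and Germain [18] obtained global solutions for large data of infinite energy in critical spaces. Here *critical* means invariant under the scaling $u_0\mapsto\lambda u_0(\lambda\,\cdot)$. Every critical space embeds into $B^{-1}_{\infty,\infty}$, so this space is the natural boundary of the theory. In dimension three, norm inflation occurs in it [3], and uniqueness fails already in $BMO^{-1}$ [11]. Deterministic existence theorems for supercritical data of negative order were recently obtained by Cheskidov and Hou [9]. Our question is a different one: do the solutions with regularized data single out one solution?

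Following Burq and Tzvetkov [4], Deng and Cui [13] proved almost sure local well-posedness for randomized data in $H^s$, $s>-1$. Nahmod, Pavlović and Staffilani [24] constructed global solutions in part of this range. For $s>-1$, however, the randomized datum lies almost surely in a subcritical Besov space; compare the observations in [1, 24]. For nonlinear heat equations, Chevyrev and Mirsajjadi [10] cover the whole subcritical range of Gaussian data, and Blömker, Cannizzaro and Romito [2] treat logarithmically subcritical data for the Burgers equation. Critical Gaussian data are studied in [7, 16] for reaction–diffusion equations, with a coupling that vanishes logarithmically with the cutoff.

The critical Gaussian datum for (1.1) is white noise. It lies outside $B^{-1}_{\infty,\infty}$, because at scale $2^{-i}$ there are places where the local Reynolds number is of order $\sqrt i$. We prove well-posedness up to a $\log\log$ factor from white noise. To our knowledge this is the first well-posedness theorem for a general class of real-valued data outside $B^{-1}_{\infty,\infty}$.

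Let $(g_k)_{k\in\mathbb Z^2\setminus0}$ be standard complex Gaussian variables on a probability space $(\Omega,\mathcal A,\mathbf P)$, independent except for the relation $g_{-k}=\overline{g_k}$. Given numbers $\alpha_k=\alpha_{-k}\ge0$, put
$$
u_0^\omega=\sum_{k\neq0}\alpha_k\,g_k(\omega)\,\frac{ik^\perp}{|k|}\,e^{2\pi ik\cdot x}.\tag{1.2}
$$
White noise corresponds to constant $\alpha_k$. We assume that, for some $C_0<\infty$,
$$
\alpha_k\le C_0\big(\log\log(16+|k|)\big)^{-25}.\tag{1.3}
$$

Our main results are the following two theorems.

**Theorem 1.1.** *Assume (1.3). There is a random field $u^\omega$ with the following properties.*

*(i) Almost surely, $u^\omega$ is a smooth solution of the equations in (1.1) on $(0,\infty)\times\mathbb T^2$, it belongs to $C([0,\infty);H^s)$ for all $s<-1$, and $u^\omega(0)=u_0^\omega$. Moreover $\|u^\omega(t)\|_{L^\infty}\le Ct^{-1/2}|\log t|^2$ for all sufficiently small $t$.*

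*(ii) Let $\chi_0:\mathbb R^2\to[-1,1]$ be even, compactly supported and equal to $1$ near the origin. Let $u^{\omega,M}$ be the global smooth solution with datum $\chi_0(D/M)u_0^\omega$. Then almost surely, as the integer $M$ tends to infinity, $u^{\omega,M}\to u^\omega$ in $C^\infty_{\rm loc}((0,\infty)\times\mathbb T^2)$ and in $C([0,T];H^s)$ for all $T<\infty$ and $s<-1$.*

**Theorem 1.2.** *Assume (1.3). Almost surely the following holds. If $u'$ is a smooth solution on $(0,T]\times\mathbb T^2$ such that $u'(t)\to u_0^\omega$ in distributions as $t\to0$, and $\|u'(t)-u^\omega(t)\|_{L^\infty}=O(t^{-1/2+\alpha})$ for some $\alpha>0$, then $u'=u^\omega$.*

**Remark.** First, suppose equality holds in (1.3). Then $u_0^\omega\notin H^{-1}$ almost surely. By Sudakov's inequality and Gaussian concentration, its Littlewood–Paley block at frequency $2^i$ has supremum at least $c2^i\sqrt i\,(\log i)^{-25}$ for large $i$. Thus $u_0^\omega\notin B^{-1}_{\infty,\infty}$, and by lower semicontinuity $\|u^\omega(t)\|_{B^{-1}_{\infty,\infty}}\to\infty$ as $t\to0$. Next, (1.2) is the randomization of [13] when the sine and cosine coefficients of each frequency have equal size. The resulting translation invariance is essential below, but isotropy is not needed. Finally, we do not reach white noise itself, even at small amplitude. The exponent $25$ is not optimized, but our method needs some power of $\log\log|k|$.

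There are two difficulties. The first is that regions of large Reynolds number occur at all small scales, and one must show that they die out instead of feeding on the surrounding flow. We use a splitting in the spirit of Calderón [5], with two new features. The small part is transported by the large part, and energy is handed from the large part to the small part at every scale. The resulting inequality is localized on lattice animals (compare [12]) in a graph of space-time boxes.

The second difficulty is that $u\otimes u$ need not be integrable at $t=0$, and at this regularity finitely many Picard iterates do not suffice. We show by Gaussian concentration that the stress of the true solution is nearly constant on large scales.

Below, $C$ and $c$ are positive constants that may depend on $C_0$ and may change from line to line. Distances are measured on the torus. Section 2 contains the estimates for truncated data, and Section 3 the proofs of the theorems.

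## 2. Preliminaries

Let $N$ be a sufficiently large integer, and put
$$
L=\log N,\quad W=N^{10},\quad \Gamma=e^{L^{3/2}},\quad \kappa=\frac1{25L},\quad \nu=L^{-4},\quad T_N=2^{-N^{1/10}},
$$
$$
r_j=2^{10(j-N)},\qquad \ell_j=r_j/L,\qquad t_j=(\ell_j/W)^2,\qquad I_j=[t_j,t_{j+1})\qquad(0\le j\le N).
$$
Let $J<N$ be the first index with $t_J\ge2T_N$. Note that $t_0\ge4^{-11N}$ and that $\Gamma$ exceeds every fixed power of $N$.

A real even multiplier $a$ is *admissible* if $|a|\le1$, $a(k)=1$ for $|k|\le2^{3N/4}$, and $a(k)=0$ for $|k|>2^N$. Fix such an $a$ and write $u_0=a(D)u_0^\omega$. This is a linear function of a finite-dimensional standard Gaussian vector $g$, and $\|u_0\|_{L^2}\le C|g|$. It is convenient to start at time $t_0$. So $u=u(t;g)$ denotes the global smooth solution of
$$
u(t)=e^{(t-t_0)\Delta}u_0-\int_{t_0}^te^{(t-s)\Delta}\mathbb P\nabla\cdot(u\otimes u)\,ds,\tag{2.1}
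$$
where $\mathbb P$ is the Leray projection. For $t\le1$, the kernel of $e^{t\Delta}\mathbb P\nabla\cdot$ is bounded by $C_*(\sqrt t+|x|)^{-3}$.

Fix a smooth radial $\chi$ with values in $[0,1]$, equal to $1$ on $\{|k|\le1\}$ and to $0$ on $\{|k|\ge2\}$. Put $S_\ell=\chi(\ell D)$, $\mathbb P_\ell=(1-S_\ell)\mathbb P$, $\Delta_i=S_{2^{-i}}-S_{2^{1-i}}$ and $\tilde\Delta_i=\Delta_{i-1}+\Delta_i+\Delta_{i+1}$.

**Weights.** An *$r$-weight* is a positive function with $m(x)\le m(y)(1+|x-y|/r)^{p'}$, where $p'$ is bounded by an absolute constant. Such a function satisfies $|\nabla m|\le Cm/r$. We write $\|F\|_m^2=\int m|F|^2$.

Let $\ell\le Cr/L$, and let $T$ be a multiplier whose symbol satisfies $|\partial^\gamma\sigma(k)|\le C_\gamma(\ell^{-1}+|k|)^{-|\gamma|}$. Away from the origin its kernel is $O(|x|^{-2}(1+|x|/\ell)^{-n})$ for every $n$. Young's and Plancherel's inequalities therefore give, for $r$-weights $m$ and $m'$,
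$$
\|m^{-1}[T,m]F\|_{m'}\le CL^{-1}\|F\|_{m'},\qquad \|TF\|_m\le(\sup|\sigma|+CL^{-1})\|F\|_m.\tag{2.2}
$$

**Cells.** For $0\le j\le N$, tile $\mathbb T^2$ by dyadic squares $q$ of side $r_j$. A *cell* of generation $j$ is a pair $Q=(j,q)$. We identify it with the box $I_j\times q$ and write $x_Q$ for the center of $q$. Two cells are adjacent if their generations differ by at most one and their closed squares meet.

This defines a finite graph of bounded degree, with distance $d$. Passing through higher generations, we see that two cells of generation $j$ satisfy
$$
d(Q,Q')\le C\log(2+|x_Q-x_{Q'}|/r_j).\tag{2.3}
$$
An *animal* is a nonempty connected set of cells. For an animal $A$ put
$$
Y_j=\sum_{Q=(j,q)}e^{-M_0d(Q,A)}(1+d(Q,A))^6,\qquad
m_j(x)=\max_{Q=(j,q)}e^{-M_0d(Q,A)}\Big(1+\frac{{\rm dist}(x,q)}{r_j}\Big)^{-p_0}.
$$
We fix $M_0$ so large that $\sum_jY_j\le C|A|$. By (2.3) we can then fix $p_0$ so that $m_j$ is comparable to $e^{-M_0d(Q,A)}$ on $q$. Thus $m_j$ is an $r_j$-weight, $m_j\le1$, $m_{j+1}\le Cm_j$ and $\int m_j\le Cr_j^2Y_j$. Moreover $m_j=1$ on the union $A_j$ of the squares of generation $j$ in $A$.

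Finally, put $p=2p_0+6$ and
$$
\rho_{r,x}(y)=(1+|x-y|/r)^{-p},\qquad \|F\|_{(r)}=\sup_xr^{-2}\int\rho_{r,x}|F|,
$$
and let $\mathcal I_j=\{i:(4\ell_{j+1})^{-1}\le2^i\le8\ell_j^{-1}\}$.

We begin with two probabilistic facts.

**Lemma 2.1.** *Let $E_0$ be the event that $\|\Delta_iu_0\|_\infty\le N2^i$ for all $i$, and that every animal $A$ satisfies*
$$
\sum_{j<J}\sum_{i\in\mathcal I_j}\|\Delta_iu_0\|_{m_j}^2\le L^{-42}(|A|+N).\tag{2.4}
$$
*Then $\mathbf P(E_0^c)\le e^{-NL/2}$.*

*Proof.* Only $i\le N+1$ matter. With $q=NL$, Bernstein's inequality gives $\mathbf E\|\Delta_iu_0\|_\infty^q\le(C\sqrt q\,2^i)^q$. The first bound follows from Markov's inequality.

The frequencies in (2.4) satisfy $\log\log|k|\ge L/20$, so $\alpha_k\le CL^{-25}$ there. The left side of (2.4) is thus a nonnegative quadratic form $\mathcal Q$ in $g$ with $\|\mathcal Q\|\le CL^{-50}$ and ${\rm tr}\,\mathcal Q\le CL^{-48}|A|$. Such a form satisfies $\mathbf P(\mathcal Q\ge2\,{\rm tr}\,\mathcal Q+3\|\mathcal Q\|y)\le e^{-y}$ by [21]. Take $y=L(|A|+N)$ and sum over animals. There are at most $2^{21N}C^n$ animals of size $n$. ∎

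**Lemma 2.2.** *Let $G(x;g)$ be a random field with translation-invariant law. Let $0\le i\le11N$ and $\mathbf P(E)\ge3/4$. Suppose that $\|G\|_\infty\le B$ on $E$, and that $\|G(g)-G(g')\|_{(2^{-i})}\le\beta$ whenever $g,g'\in E$ and $|g-g'|\le N$. Then*
$$
\big\|1_E\|\Delta_iG\|_\infty\big\|_{L^N(\Omega)}\le C(\beta+Be^{-N/4}).
$$

*Proof.* Let $H$ be a component of $\Delta_iG$ and let $\mu$ be a median of $H(x)$. We may take $\mu$ independent of $x$, and $|\mu|\le CB$. The sets $E\cap\{H(x)\le\mu\}$ and $E\cap\{H(x)\ge\mu\}$ both have probability at least $1/4$. Maurey's inequality [22] states that $\mathbf E\,e^{{\rm dist}(g,\Sigma)^2/4}\le1/\mathbf P(\Sigma)$. Hence
$$\mathbf P\big(E\cap\{|H(x)-\mu|>C\beta\}\big)\le8e^{-N^2/4},$$
and so $\mathbf E[1_E\|H-\mu\|_{L^N}^N]\le(C\beta)^N+8(CB)^Ne^{-N^2/4}$. Since $H$ has mean zero, Bernstein's inequality gives $\|H\|_\infty\le C\|H\|_{L^N}\le2C\|H-\mu\|_{L^N}$. ∎

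Next we estimate the linearized flow. Let $0\le b\le CN^2s^{-1/2}$ be a function on part of $[t_0,t_J]\times\mathbb T^2$, extended by zero. Put
$$
\mathcal B_bF(t,x)=C_*\int_{t_0}^t\!\!\int\frac{b(s,y)F(s,y)}{(\sqrt{t-s}+|x-y|)^3}\,dy\,ds,\qquad c_Q(b)=\int_{I_j}\sup_qb^2\,ds .
$$
We have $\sqrt t\int_{t_0}^t(t-s)^{-1/2}s^{-1}ds\le CN$. Hence, both for the sup norm and for the norms $\|\cdot\|_{(r)}$,
$$
\sqrt t\,\|\mathcal B_bF(t)\|\le N^4\sup_{s\le t}\sqrt s\,\|F(s)\|.\tag{2.5}
$$

**Lemma 2.3.** *Suppose that $\sum_{Q\in S}c_Q(b)\le CL^{-20}|S|+H$ for every animal $S$ containing the cell of $(t,x)$, where $H\ge0$. If $t_0\le s_0\le t$ and $0\le F\le s^{-1/2}1_{s\ge s_0}$, then for all $n\ge0$*
$$
\sqrt t\,\mathcal B_b^nF(t,x)\le2^{-n}e^{L^5H}(t/s_0)^{2\nu}.
$$

*Proof.* For $n\ge1$, write $\mathcal B_b^nF(t,x)$ as an integral over points $(s_l,y_l)$, $1\le l\le n$, with increasing times. Put $(s_{n+1},y_{n+1})=(t,x)$ and $z_l=|y_{l+1}-y_l|/\sqrt{s_{l+1}}$.

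Consider the path that stays at $y_l$ during $[s_l,s_{l+1}]$ and then jumps to $y_{l+1}$. By (2.3), its cells lie in an animal $S$ with $|S|\le C\big(n+\log(t/s_1)+\sum_l\log(1+z_l)\big)$. The numbers $h_l=\int_{s_l}^{s_{l+1}}b(s,y_l)^2ds$ have sum at most $\sum_Sc_Q(b)$. Therefore
$$
1\le2^ne^{L^5H}(t/s_1)^\nu\prod_le^{-L^5h_l}(1+z_l)^{1/2}.
$$
Insert this factor in the integral, and write $s_1^{-1/2}=t^{-1/2}(t/s_1)^\nu\prod_l(s_{l+1}/s_l)^{1/2-\nu}$. It then suffices to show that each successive integration contributes at most $1/4$. After rescaling $s_{l+1}$ to $1$, that integral is at most
$$
C\int_{\mathbb R^2}\int_0^1\frac{(1+|z|)^{1/2}}{(\sqrt{1-s}+|z|)^3}\,b(s,z)\,e^{-L^5\int_s^1b(\cdot,z)^2}\,s^{\nu-1/2}\,ds\,dz .
$$
The region $|z|\le N^{-3}$ contributes $O(1/N)$, because $b\le CN^2s^{-1/2}$. Elsewhere we apply Cauchy–Schwarz in $s$, using $\int_0^1b^2e^{-2L^5\int_s^1b^2}ds\le L^{-5}$. This gives the bound
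$$
CL^{-5/2}\int_{|z|>N^{-3}}\Big(\frac{\nu^{-1/2}}{(1+|z|)^3}+\frac1{|z|^2(1+|z|)}\Big)(1+|z|)^{1/2}dz\le CL^{-1/2}.\qquad∎
$$

We now come to the main a priori estimate. For $j\le J$, let $E_j$ be the subset of $E_0$ on which
$$
\int_{I_{j'}}\|\Delta_i(u\otimes u)\|_\infty\,ds\le\Gamma\,(4^it_{j'})^\kappa\qquad\text{for all }j'<j\text{ and }i\ge0.\tag{2.6}
$$

**Lemma 2.4.** *Let $j<J$ and $g\in E_j$. Then*
$$
\sqrt t\,\|u(t)\|_\infty\le N^2,\qquad t\,\|\nabla u(t)\|_\infty\le CN^4\qquad(t_0\le t\le t_{j+1}),\tag{2.7}
$$
*and every animal $S$ satisfies*
$$
\sum_{Q\in S}c_Q\big(|u|1_{t<t_{j+1}}\big)\le L^{-20}(|S|+N).\tag{2.8}
$$

*Proof.* Put $\delta=L^{-15}$, $\bar\delta=L^{-13}$, $\eta=L^{-31}$ and $\varepsilon_j=\sqrt{t_j}/W^3$. On $I_j$ write $r=r_j$, $\ell=\ell_j$, $\rho_x=\rho_{r,x}$ and $\tau=t-t_j+\varepsilon_j^2$.

On $I_0$, (2.7) follows from the classical local theory, because $\|u_0\|_{C^1}\le CN4^N$. At later times the second bound in (2.7) follows from the first. Indeed, a solution bounded by $B$ on $[t-B^{-2},t]$ satisfies $\|\nabla u(t)\|_\infty\le CB^2$ [19, Section 4].

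We construct a decomposition $u=V+U+v$ by induction on $j$. The induction hypothesis is that all the estimates below hold before time $t_j$, and that
$$
\sup_x\|v(t_j)\|_{\rho_x}\le N.\tag{2.9}
$$
In Steps 1–3 we assume the first bound of (2.7) up to some time in $I_j$. Step 3 improves this bound, so by continuity it holds on all of $\overline{I_j}$.

*Step 1: The decomposition.* On $I_j$ set
$$V=S_\ell u,\qquad U=\nabla^\perp\Psi,\qquad Z=U+V,\qquad v=u-Z.$$
Let $X_{s,t}(x)$ be the position at time $s$ of the trajectory of $v$ that is at $x$ at time $t$. The function $\Psi$ is defined by
$$
\Psi(t)=\sum_i\tilde\Delta_i\Big[\int_{t_0}^te^{(t-s)\Delta}\big((\Delta_if(s))\circ X_{s,t}\big)ds+\sum_{t_1\le t_{j'}\le t}e^{(t-t_{j'})\Delta}\big((\Delta_if_{j'})\circ X_{t_{j'},t}\big)\Big].\tag{2.10}
$$
The sources have mean zero. On $I_j$ the first is given by $\nabla^\perp f=-\mathbb P_\ell\nabla\cdot(Z\otimes Z)$. To define $f_{j+1}$, put
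$$
v^\sharp=(1-S_{\ell_{j+1}})u(t_{j+1})-U(t_{j+1}^-),\qquad e(x)=\|v^\sharp\|_{\rho_x}^2,\qquad\lambda=\frac{\delta}{\sqrt{\delta^2+e}},\qquad\Pi=\mathbb P_{2\ell_{j+1}},
$$
and let $\nabla^\perp f_{j+1}=S_{\varepsilon_{j+1}}\Pi(\lambda v^\sharp)$.

Note that $v(t_0)=0$, so (2.9) holds for $j=0$. On $I_j$ the spectra of $U$ and $v$ lie in $\{|k|\ge1/(16\ell)\}$. Hence $v^\sharp$ has spectrum in $\{|k|\ge1/\ell_{j+1}\}$, and $\Pi v^\sharp=v^\sharp$. The function $\lambda$ is an $r$-weight with exponent $p/2$. By Cauchy–Schwarz,
$$
\|\Delta_if_{j+1}\|_\infty\le C\sup_x\lambda(x)\sqrt{e(x)}\le C\delta .
$$

For a suitable $c>0$, put
$$
\Theta_i(t)=\int_{t_0}^te^{-c4^i(t-s)}\|\Delta_if(s)\|_\infty ds+\sum_{t_1\le t_{j'}\le t}e^{-c4^i(t-t_{j'})}\|\Delta_if_{j'}\|_\infty .
$$
The $i$-th term of (2.10) is bounded by $C\Theta_i$, whatever the flow may be. Also $\Theta_i=0$ if $2^i<1/(4\ell)$. We claim that
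$$
\Theta_i\le CL\delta(1+2^i\sqrt\tau)^{-3},\qquad\|Z\|_\infty+\sqrt\tau\,\|\nabla Z\|_\infty\le\bar\delta/\sqrt\tau.\tag{2.11}
$$
By (2.1) and (2.7) we have $\|\Delta_iu\|_\infty\le CN^52^i$. Hence $\|V\|_\infty+\ell\|\nabla V\|_\infty\le CN^5/\ell$, and the first bound in (2.11) implies the second, with a gain of $C/L$.

Conversely, assume the second bound. Then
$$\|\Delta_if(s)\|_\infty\le C\bar\delta^2\tau(s)^{-1}\big(1+2^i\sqrt{\tau(s)}\big)^{-1},\qquad \int_{I_{j'}}\frac{ds}{\tau(s)}\le CL.$$
Since $\tau\ge ct/W^6$, the frequency $2^i$ has received sources from at most $n_i=CL\log(2+2^i\sqrt\tau)$ generations. We estimate three contributions to $\Theta_i$.

- The terms $f_{j'}$ contribute at most $Cn_i\delta e^{-c4^i\tau}$. For $j'=j$ we use that $\Delta_if_j=0$ unless $2^i\le C/\varepsilon_j$.
- The times $s\le t-\tau/2$ contribute at most $Cn_iL\bar\delta^2e^{-c4^i\tau/2}$.
- The remaining times satisfy $\tau(s)\ge\tau/2$ and contribute at most $C\bar\delta^2(1+2^i\sqrt\tau)^{-3}$.

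As $L\bar\delta^2\le\delta$, the first bound in (2.11) follows.

Thus the map $U\mapsto\nabla^\perp\Psi$ defined by (2.10) preserves the second bound in (2.11). It is a contraction in the sup norm on time intervals of a small length depending only on $N$. Indeed, a change of the flow costs one factor $2^i$, and $\sum_i4^i\Theta_i<\infty$. A change of $f$ gains the square root of the length of the interval. Hence $U$ exists and (2.11) holds. In particular $\sum_i\Theta_i\le C\bar\delta$.

*Step 2: The energy inequality on $I_j$.* Differentiating (2.10), we obtain
$$(\partial_t-\Delta)\Psi+v\cdot\nabla\Psi=f+R.$$
Here $R$ is the superposition of the commutators $[v\cdot\nabla,K]\theta$, where $K=\tilde\Delta_ie^{(t-s)\Delta}$ and $\theta$ is the corresponding transported source. Since $\nabla\cdot v=0$, we have, as in [14],
$$
[v\cdot\nabla,K]\theta(x)=\int(v(x)-v(y))\cdot\nabla K(x-y)\,\theta(y)\,dy .
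$$
Therefore, for every $r$-weight $m$,
$$\|R\|_m\le C\sum_i\Theta_i\|\nabla v\|_m\le C\bar\delta\|\nabla v\|_m.$$
With $T=u\otimes u-Z\otimes Z$, the equation for $v$ is
$$
(\partial_t-\Delta)v=-\mathbb P_\ell\nabla\cdot T+\nabla^\perp(v\cdot\nabla\Psi)-\nabla^\perp R .
$$
We test it with $mv$. This is allowed, since $v\in L^2_tH^1$ and $\partial_tv\in L^2_tH^{-1}$. We have
$$
\mathbb P_\ell(mv)=mv-S_\ell(mv)-(1-S_\ell)\nabla\Delta^{-1}(v\cdot\nabla m).
$$
By (2.2), removing $\mathbb P_\ell$ therefore produces an error of at most $C\ell^{-1}\|T\|_m\|v\|_m$. Moreover $\|T\|_m\le(\|u\|_\infty+\|Z\|_\infty)\|v\|_m$.

Next, $\nabla^\perp(v\cdot\nabla\Psi)=v\cdot\nabla U-U\cdot\nabla v$. Hence
$$
-\nabla\cdot T+\nabla^\perp(v\cdot\nabla\Psi)=-(u+U)\cdot\nabla v-v\cdot\nabla V .
$$
The term $v\cdot\nabla U$ has cancelled, which is the purpose of the transport in (2.10). We integrate the first term on the right by parts and use $\|\nabla V\|_\infty\le C\|u\|_\infty/\ell$ for the second. This gives
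$$
\frac d{dt}\|v\|_m^2+\|\nabla v\|_m^2\le\frac{CN^2}{\ell\sqrt\tau}\|v\|_m^2 .
$$
Since $\int_{I_j}(\ell\sqrt\tau)^{-1}dt\le C/W$, we obtain
$$
\|v(t)\|_m^2+\int_{t_j}^t\|\nabla v\|_m^2\,ds\le(1+N^{-7})\|v(t_j)\|_m^2\qquad(t\in I_j).\tag{2.12}
$$
For $m=\rho_x$ the right side is at most $2N^2$, by (2.9).

*Step 3: The pointwise bound.* Let $t\ge t_1$. The set of $s\in[t/4,t/2]$ with $\tau(s)\ge t/8$ has measure at least $t/8$. For such $s$, the vorticity equation gives
$${\rm curl}\,u(t,x)=\int\Phi(y)\,{\rm curl}\,u(s,y)\,dy,$$
where $\Phi$ is the probability density of the backward diffusion with drift $u$.

Nash's bound $\Phi\le C/t$ holds with a constant independent of the divergence-free drift [25, 6]. The drift moves a point by at most $2N^2\sqrt t$, which is less than the scale $r$ at time $s$. So $\int\Phi/\rho_x\le C$. By (2.11) and Cauchy–Schwarz,
$$
|{\rm curl}\,u(t,x)|\le Ct^{-1}+Ct^{-1/2}\|\nabla v(s)\|_{\rho_x}.
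$$
Averaging in $s$ and using (2.12), we get $t\|{\rm curl}\,u(t)\|_\infty\le CN$. Hence $\|(1-S_{\sqrt t})u\|_\infty\le CN/\sqrt t$.

We also have $\|S_{\sqrt t}v\|_\infty\le CN/\sqrt t$ by (2.12), and $\|S_{\sqrt t}Z\|_\infty\le C/\sqrt t$ by the bounds on $\Theta_i$ and $V$. Thus $\sqrt t\,\|u(t)\|_\infty\le CN$, and (2.7) follows.

*Step 4: The estimate on animals.* For a cell $Q$ of generation $j'\le j$ put
$$
D_Q=\int_{I_{j'}}\|\nabla v\|_{\rho_{x_Q}}^2dt+(\lambda e)(x_Q),
$$
where $\rho,\lambda,e$ are those of generation $j'$. For higher generations put $D_Q=0$.

Let $A$ be an animal maximizing $\sum_AD_Q-\eta|A|$. If $Q\notin A$, adding a shortest path from $A$ to $Q$ shows that $D_Q\le\eta\,d(Q,A)$. Since $\eta\le\delta^2$, it follows that
$$
e\le C\eta\,d(Q,A)^2\quad\text{on the square of each }Q\notin A\text{ of generation at most }j.\tag{2.13}
$$
We follow the energy with the weights attached to $A$ through one generation. The argument is the same for every generation up to $j$, so we call that generation $j$ and write $m=m_j$ and $Y=Y_j$. By (2.9) and (2.12),
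$$
\|v(t_{j+1}^-)\|_m^2+\int_{I_j}\|\nabla v\|_m^2dt\le\|v(t_j)\|_m^2+CN^{-5}Y.\tag{2.14}
$$
Three things happen at time $t_{j+1}$.

*(a) New frequencies enter.* We have $v^\sharp=v(t_{j+1}^-)+F$, where $F=(S_\ell-S_{\ell_{j+1}})u(t_{j+1})$. Let $S=S_{\ell/2}$, so that $SF=F$, and let $B^2=\sum_{i\in\mathcal I_j}\|\Delta_iu(t_{j+1})\|_m^2$. Then
$$
\|v^\sharp\|_m^2-\|v(t_{j+1}^-)\|_m^2\le2\int S(mv^\sharp)\cdot F\le CB\,\|S(mv^\sharp)\|_{1/m}.
$$
Outside $A_j$ we use $|S(mv^\sharp)|\le Cm\sqrt e/\ell$ and (2.13). On $A_j$ we write
$$
S(mv^\sharp)=S(1-S_{\ell_{j+1}})u-SU-S\big((1-m)v^\sharp\big).
$$
Here $\|SU\|_\infty\le C\bar\delta/\ell$, and $(1-m)v^\sharp$ vanishes on $A_j$, so (2.13) applies to it. Altogether
$$\|S(mv^\sharp)\|_{1/m}\le CB+CL(\bar\delta+\sqrt\eta)\sqrt Y,$$
and therefore
$$
\|v^\sharp\|_m^2\le\|v(t_{j+1}^-)\|_m^2+CL^9B^2+CL^{-33}Y.\tag{2.15}
$$

To bound $B$, let $i\in\mathcal I_j$ and consider $\int_{I_{j'}}\|\Delta_i(u\otimes u)\|_\infty ds$ for $j'\le j$. If $j'<j-L^3$, it is at most $\Gamma e^{-cL^2}$, by (2.6). Otherwise we use $|u|^2\le2|Z|^2+2|v|^2$ with (2.11) and (2.12), which gives the bound $CL\bar\delta^2+CN^2W^{-2}$. The sum over $j'$ is thus at most $CL^4\bar\delta^2=CL^{-22}$. By (2.1),
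$$
B^2\le C\sum_{i\in\mathcal I_j}\|\Delta_iu_0\|_m^2+CL^{-42}Y.\tag{2.16}
$$

*(b) Energy is handed to $U$.* Put $v^\flat=v^\sharp-\Pi(\lambda v^\sharp)$. Then $v(t_{j+1})=v^\flat+(1-S_{\varepsilon_{j+1}})\Pi(\lambda v^\sharp)$. By (2.7) and (2.11),
$$\|v^\sharp\|_m\le N^{13}\sqrt Y,\qquad \|v(t_{j+1})-v^\flat\|_m\le C\varepsilon_{j+1}\|\nabla(\lambda v^\sharp)\|_m\le N^{-15}\sqrt Y.$$
Replacing $v(t_{j+1})$ by $v^\flat$ therefore changes the squared norms below by $O(Y/N^2)$.

Using $\Pi v^\sharp=v^\sharp$, $\lambda\le1$ and (2.2), we find
$$
\int mv^\sharp\cdot\Pi(\lambda v^\sharp)=\int\lambda v^\sharp\cdot\Pi(mv^\sharp)\ge\Big(1-\frac CL\Big)\|v^\sharp\|_{m\lambda}^2,\qquad\|\Pi(\lambda v^\sharp)\|_m^2\le\Big(1+\frac CL\Big)\|v^\sharp\|_{m\lambda}^2 .
$$
The weight $m\lambda$ has exponent $p-3$, so Fubini's theorem gives $r^{-2}\int m\lambda e\le C\|v^\sharp\|_{m\lambda}^2$. Hence
$$
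\|v^\flat\|_m^2\le\|v^\sharp\|_m^2-c\sum_{Q=(j,q)\in A}(\lambda e)(x_Q).\tag{2.17}
$$

*(c) The weight changes.* We have $m_{j+1}\le m$ on $A_j$ and $m_{j+1}\le Cm$ elsewhere. Also $v^\flat=\Pi((1-\lambda)v^\sharp)$, and $1-\lambda(y)\le\delta^{-2}e(y)\le\delta^{-2}e(x)/\rho_x(y)$. Applying (2.2) with the weight $\rho_{x_Q}^3$ gives $\int_q|v^\flat|^2\le C\delta^{-4}e(x_Q)^3$. By (2.13),
$$
\|v^\flat\|_{m_{j+1}}^2\le\|v^\flat\|_m^2+C\eta^3\delta^{-4}Y=\|v^\flat\|_m^2+CL^{-33}Y.\tag{2.18}
$$

Now add (2.14)–(2.18) over all generations up to $j$. We use $v(t_0)=0$, (2.4), and the inequality $\sum_{Q=(j,q)\in A}\rho_{x_Q}\le Cm_j$. The result is
$$\sum_AD_Q\le CL^{-33}(|A|+N)\le\eta(|A|+N).$$
By the maximality of $A$, every animal $S$ satisfies
$$
\sum_{Q\in S}D_Q\le\eta(|S|+N).\tag{2.19}
$$

*Step 5: Conclusion.* Taking a single cell in (2.19) gives $\sup\sqrt e\le C\eta N/\delta$. By (2.2), this proves (2.9) at time $t_{j+1}$.

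It remains to prove (2.8). On $I_j$, each block satisfies $|\Delta_iv(x)|\le C\|\nabla v\|_{\rho_x}$, and only $O(L)$ blocks with $2^i\le W^7/\sqrt t$ are nonzero. Since $\|\nabla v\|_\infty\le CW^6/t$, the higher blocks contribute at most $C/(W\sqrt t)$. Together with (2.11), this gives $c_Q(|u|)\le CL^{-25}+CL^2D_Q$ for all cells of generation at most $j$. So (2.8) follows from (2.19). ∎

The last lemma shows that a moderate change of the noise has little effect on spatial averages.

**Lemma 2.5.** *Let $j<J$, $g,g'\in E_j$ and $|g-g'|\le N$. Then for $t_0\le t\le t_{j+1}$ and $\sqrt t\le r\le1$,*
$$
\sqrt t\,\|u(t;g)-u(t;g')\|_{(r)}\le N^C(t/r^2)^\kappa .
$$

*Proof.* Let $w$ be the difference and $w_0$ the heat flow of its datum. Let $b=|u(g)|+|u(g')|$ up to time $t$. Then $|w|\le|w_0|+\mathcal B_b|w|$. By (2.8), $\sum_Sc_Q(b)\le\gamma(|S|+N)$ with $\gamma=4L^{-20}$.

Fix $x_0$. Among the animals containing the cell of $(t,x_0)$, let $S_*$ maximize $\sum_Sc_Q(b)-2\gamma|S|$. Comparison with a single cell gives $|S_*|\le N+2$. Put $b'=b1_{S_*^c}$. By maximality, $\sum_Sc_Q(b')\le2\gamma|S|$ for every animal $S$ containing that cell. By (2.3), Lemma 2.3 therefore applies to $b'$ at any point $(t,x)$, with
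$$e^{L^5H}\le(2+|x-x_0|/\sqrt t)^\nu.$$

We treat the cells of $S_*$ as sources:
$$
|w|\le\sum_{n\ge0}\mathcal B_{b'}^nF,\qquad F=|w_0|+\mathcal B_b(1_{S_*}|w|).
$$
We have $\|w_0(s)\|_{(r)}\le Cr^{-1}\|w_0(s)\|_{L^2}\le CN/r$. At time $s$, the set $S_*$ has area at most $N^Cs$. With Lemma 2.1, (2.5) and (2.7), this gives, for $s\le t$,
$$
\sqrt s\,\|F(s)\|_\infty\le N^C,\qquad\sqrt s\,\|F(s)\|_{(r)}\le N^C\sqrt s/r .
$$
Let $t_{j'}\le t$, $F_{j'}=F1_{I_{j'}}$ and $\Lambda=r^2/t_{j'}$. Using either (2.5) or Lemma 2.3, we obtain
$$
\sqrt t\;r^{-2}\!\int\rho_{r,x_0}\,\mathcal B_{b'}^nF_{j'}(t)\,dx\le N^C\min\{N^{4n}\Lambda^{-1/2},\,2^{-n}\Lambda^{3\nu}\}.
$$
Use the first bound for $n\le\log\Lambda/(16L)$ and the second for larger $n$. Since $(\log2)/16>1/25$, the sum over $n$ is at most $N^C\Lambda^{-\kappa}$. Summing over $j'$ and taking the supremum over $x_0$ completes the proof. ∎

## 3. Proofs of Theorems 1.1 and 1.2

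**Proof of Theorem 1.1.** In Steps 1 and 2 we keep the initial time $t_0$.

*Step 1: The event $E_J$ has overwhelming probability.* Suppose that $j<J$ and $\mathbf P(E_j)\ge3/4$. Let $s\in I_j$ and $2^i\le s^{-1/2}$. By Lemmas 2.4 and 2.5, Lemma 2.2 applies to $G=s\,u\otimes u$, with $B=N^4$ and $\beta=N^C(4^is)^\kappa$. Since $t_0^\kappa\ge e^{-N/4}$, we get
$$
\big\|1_{E_j}\|\Delta_i(u\otimes u)(s)\|_\infty\big\|_{L^N(\Omega)}\le N^Cs^{-1}(4^is)^\kappa .
$$
For $2^i>s^{-1/2}$, and in particular for $i>11N$, this bound holds pointwise on $E_j$ by (2.7). Integrate over $I_j$ and apply Minkowski's and Markov's inequalities. This gives $\mathbf P(E_j\setminus E_{j+1})\le12N\cdot N^{-N}$. By induction and Lemma 2.1,
$$
\mathbf P(E_J^c)\le e^{-NL/3}.\tag{3.1}
$$

Let $y=u-e^{(t-t_0)\Delta}u_0$. On $E_J$, (2.6) and (2.7) give, for $t\le2^{1-N}$,
$$\|\Delta_iy(t)\|_\infty\le\Gamma^22^i\min\{1,(4^i2^{-N})^\kappa\}.$$
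Consequently
$$
\|y(t)\|_{H^s}\le C_se^{-\sqrt N}\qquad(t\le2^{1-N},\ s<-1).\tag{3.2}
$$

*Step 2: Comparison of two truncations.* Let $u$ and $\tilde u$ correspond to two admissible multipliers. We expand $u-\tilde u=\sum_nw_n$, where $w_0=e^{(t-t_0)\Delta}(u_0-\tilde u_0)$ and
$$
w_{n+1}=-\int_{t_0}^te^{(t-s)\Delta}\mathbb P\nabla\cdot G_n\,ds,\qquad G_n=w_n\otimes u+\tilde u\otimes w_n .
$$
The terms of low order will be small by cancellation, and those of high order by Lemma 2.3.

Put $\theta=2^{-3N/2}$ and $n_0=\lfloor N/L^3\rfloor$. Let $\Sigma_0$ be the intersection of the two events $E_J$. We construct decreasing events $\Sigma_n$, $n\le n_0$, with $\mathbf P(\Sigma_n\setminus\Sigma_{n+1})\le12N\cdot N^{-N}$, such that
$$
\sqrt t\,\|w_n(t)\|_\infty\le\Gamma^{n+1}(\theta/t)^\kappa,\qquad\sqrt t\,\|w_n(t;g)-w_n(t;g')\|_{(r)}\le\Gamma^{n+1}(\theta/r^2)^\kappa.\tag{3.3}
$$
Here $t\le t_J$, $\sqrt t\le r\le1$, $g,g'\in\Sigma_n$ and $|g-g'|\le N$.

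The spectrum of $w_0$ lies in $\{|k|\ge\theta^{-1/2}\}$. So the left sides for $n=0$ are at most $CN\min\{1,\theta/t\}$ and $CN\min\{1,\sqrt\theta/r\}$, and (3.3) holds for $n=0$.

Assume (3.3) for some $n$. By (2.7) and Lemma 2.5, for $r\ge\sqrt s$,
$$
s\|G_n(s)\|_\infty\le N^C\Gamma^{n+1}(\theta/s)^\kappa,\qquad s\|G_n(s;g)-G_n(s;g')\|_{(r)}\le N^C\Gamma^{n+1}(\theta/r^2)^\kappa.\tag{3.4}
$$
Integrating the second bound as in (2.5) gives the second inequality of (3.3) for $n+1$.

The field $G_n$ has translation-invariant law. We apply Lemma 2.2 when $2^i\le s^{-1/2}$, and the first bound in (3.4) otherwise. As in Step 1, we obtain an event $\Sigma_{n+1}$ on which
$$
\int_{t_0}^{t_J}\|\Delta_iG_n\|_\infty ds\le N^C\Gamma^{n+1}(4^i\theta)^\kappa\qquad\text{for all }i\ge0 .
$$
On this event, the times $s\le t/2$ contribute to $\|w_{n+1}(t)\|_\infty$ at most
$$
N^C\Gamma^{n+1}\sum_i2^ie^{-c4^it}(4^i\theta)^\kappa\le N^C\Gamma^{n+1}t^{-1/2}(\theta/t)^\kappa .
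$$
The times $s\ge t/2$ satisfy the same bound, by (3.4). As $N^C\le\Gamma$, this proves (3.3) for $n+1$.

Now let $2^{-N}\le t\le t_J$. Then $(\theta/t)^\kappa\le e^{-cN/L}$, while $\Gamma^{n_0+1}\le e^{2N/L^{3/2}}$. For $n>n_0$ we use $|w_n|\le\mathcal B_b^n|w_0|$ with $b=|u|+|\tilde u|$. By (2.8) and Lemma 2.3, applied with $H=4L^{-20}N$, we get $\sqrt t\,\|w_n\|_\infty\le2^{-n}e^{CN/L^4}$. Summing over $n$, we conclude that outside an event of probability $e^{-NL/4}$,
$$
\sqrt t\,\|u(t)-\tilde u(t)\|_\infty\le e^{-N/(2L^3)}\qquad(2^{-N}\le t\le t_J).\tag{3.5}
$$

*Step 3: Passage to the limit.* We now return to the initial time $0$. After this shift, (2.7) holds on $(0,T_N]$, (3.2) on $[0,2^{-N}]$, and (3.5) on $[2^{-N},T_N]$.

Let $u_N$ be the solution whose datum is truncated sharply to $|k|\le2^N$. Let ${\rm supp}\,\chi_0\subset\{|k|\le R_0\}$. Let $\mathcal U_N$ consist of $u_N$, $u_{N-1}$ and the solutions $u^{\omega,M}$ with $\lceil\log_2(R_0M)\rceil=N$. For large $N$ these are at most $C2^N$ solutions, all with admissible multipliers. By the Borel–Cantelli lemma, there is almost surely a large $N_0$ such that the above estimates hold for all members and pairs of $\mathcal U_N$, for all $N\ge N_0$.

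Put $T^*=2^{-N_0}$. We claim that for $N>N_0$ and $u\in\mathcal U_N$,
$$
\sqrt t\,\|u(t)-u_{N-1}(t)\|_\infty\le e^{-\sqrt N}\qquad(2^{-N}\le t\le T^*).\tag{3.6}
$$
Suppose this is known for the indices below $N$. For $t\le T^*$ let $n(t)=\lceil\log_2(1/t)\rceil$. Telescoping from $u_{n(t)}$ and using (2.7), we get
$$
\sqrt t\,\|u_{N-1}(t)\|_\infty\le n(t)^2+1\qquad\text{whenever }n(t)\le N-1.\tag{3.7}
$$
For $t\le T_N$, (3.6) follows from (3.5). If $T_N<T^*$, then (3.7) gives $\int_{T_N}^{T^*}\|u_{N-1}\|_\infty^2dt\le C\sqrt N$. The difference $w=u-u_{N-1}$ satisfies
$$
\frac d{dt}\|w\|_{L^2}^2\le\tfrac12\|u_{N-1}\|_\infty^2\|w\|_{L^2}^2 .\tag{3.8}
$$
So (3.5) yields $\|w\|_{L^2}\le e^{-N/(3L^3)}$ on $[T_N,T^*]$. On this interval $\|{\rm curl}\,w\|_\infty\le CN^4/T_N$, by (2.7) and the maximum principle. The inequality $\|w\|_\infty^2\le C\|w\|_{L^2}\|{\rm curl}\,w\|_\infty$ now proves (3.6).

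The right side of (3.6) is summable in $N$. Hence $u_N$ converges, uniformly on compact subsets of $(0,T^*]$, to a limit $u^\omega$ that does not involve $\chi_0$. The solutions $u^{\omega,M}$ converge to the same limit. By parabolic smoothing and the classical two-dimensional theory, the convergence holds in $C^\infty_{\rm loc}((0,\infty)\times\mathbb T^2)$, and $u^\omega$ is a global smooth solution. The pointwise bound in (i) follows from (3.7).

Finally, let $s<-1$. Let $y$ and $y_{N-1}$ be the nonlinear parts of $u\in\mathcal U_N$ and of $u_{N-1}$. We use (3.2) up to time $2^{-N}$, and Duhamel's formula with (3.6) and (3.7) afterwards. This gives
$$
\sup_{t\le T^*}\|y(t)-y_{N-1}(t)\|_{H^s}\le C_sN^3e^{-\sqrt N},
$$
which is summable. The linear parts converge in $C([0,T^*];H^s)$, because $u_0^\omega\in H^s$ almost surely. Thus the solutions converge in $C([0,T];H^s)$ for every $T$, and $u^\omega(0)=u_0^\omega$. This completes the proof of Theorem 1.1. ∎

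**Proof of Theorem 1.2.** We work on the event of Step 3 for the sharp truncations. Let $w=u'-u^\omega$ and $b=|u'|+|u^\omega|$. By assumption and Theorem 1.1(i), $\|b\,w\|_\infty\le Ct^{\alpha-1}|\log t|^2$ near $t=0$, where we may assume $\alpha<1/2$. So $w$ satisfies Duhamel's formula from time $0$ with zero datum.

Let $N$ be large and put $b_N=b1_{[2^{-N},T_N]}$. On $[2^{-N},T_N]$ we then have
$$
|w|\le CN^22^{-\alpha N}t^{-1/2}+\mathcal B_{b_N}|w| .
$$
By (3.6), $b_N\le2|u_N|+N^{-1}t^{-1/2}$. Hence (2.8) shows that Lemma 2.3 applies to $b_N$, after the time shift by $t_0$, with $H=CL^{-20}N$. It follows that $\|w(T_N)\|_\infty\le2^{-\alpha N/2}$ for large $N$.

By (3.7), $\int_{T_N}^T\|u^\omega\|_\infty^2dt\le C\sqrt N$ for large $N$. The energy inequality (3.8), with $u^\omega$ in place of $u_{N-1}$, gives
$$\|w(t)\|_{L^2}\le2^{-\alpha N/2}e^{C\sqrt N}\qquad(T_N\le t\le T).$$
Letting $N\to\infty$, we obtain $w=0$. This completes the proof of Theorem 1.2. ∎
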